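\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}
\newtheorem*{theoa}{Theorem A}
\newtheorem*{theob}{Theorem B}
\newtheorem*{theoc}{Theorem C}
\newtheorem*{theod}{Theorem D}
\newtheorem*{theoe}{Theorem E}

\title{On free subgroups of groups of diffeomorphisms of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Tits alternative for the entropy of finitely generated groups of smooth diffeomorphisms of a closed surface. Either the average topological entropy of the words of length $n$ is $o(n)$, or the group contains a free subgroup of rank $2$ on which entropy is proportional to cyclically reduced length, up to a factor arbitrarily close to $1$. No invariant measure and no condition on isotopy classes are assumed. In every dimension, we prove that a hyperbolic measure over a symmetric random walk, stationary or not, forces random subgroups to be free.
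\end{abstract}

\section{Introduction}

A group of orientation-preserving homeomorphisms of the circle is abelian if it is periodic, and it contains a free subgroup if it preserves no probability measure (see \cite{margulis}). Here \emph{periodic} means that every element has finite order, and free subgroups are understood to be nonabelian. On surfaces, these two statements lead to the Burnside problem and to the search for a Tits alternative.

The Burnside problem asks whether a finitely generated periodic group of homeomorphisms must be finite. Guelman and Liousse \cite{gl} proved this for closed orientable surfaces of genus at least $2$ (see also \cite{seo}). On the sphere, Conejeros \cite{conejeros} proved it for groups of bounded exponent that are $2$-groups, or that preserve area and contain an involution. Hurtado, Kocsard and Rodr\'iguez-Hertz \cite{hkr} proved it for groups of smooth area-preserving diffeomorphisms of bounded exponent. Their first step is to show that periodicity excludes hyperbolic behavior along long words.

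For linear groups, the Burnside property follows from the Tits alternative \cite{tits}. It is therefore natural to ask which dynamical consequences of periodicity already follow from the absence of free subgroups. We answer this question for entropy. We do not settle the Burnside problem for homeomorphisms of the sphere: all our results concern $C^\infty$ diffeomorphisms of closed connected manifolds, and none of them is a finiteness theorem.

For an element $w$ of the free group $F_k$, let $\|w\|$ be the length of its cyclic reduction.

\begin{theoa}
Let $G$ be a group of diffeomorphisms of a closed surface, generated by a finite symmetric set $S$. Then the limit
$$h=\lim_{n\to\infty}\frac{1}{n|S|^n}\sum_{s_1,\dots,s_n\in S}\htop(s_1\cdots s_n)$$
exists. If $h>0$, then for every $\eps\in(0,1)$ there are $a,b\in G$ and $H>0$ such that
$$(1-\eps)H\|w\|\le \htop(w(a,b))\le(1+\eps)H\|w\|\qquad\text{for all }w\in F_2.$$
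In particular, $h=0$ if $G$ has no free subgroup.
\end{theoa}

The last assertion applies to all amenable groups and to all groups satisfying a law. The average cannot be replaced by a maximum, as a cyclic group generated by a map of positive entropy shows.

The elements $a$ and $b$ will be chosen at random. Let $p$ be a finitely supported probability measure on the diffeomorphisms of a manifold. It is \emph{symmetric} if $p(s)=p(s^{-1})$ for all $s$. A \emph{random element of length $n$} is a product of $n$ independent maps with law $p$. In Section 2 we recall the entropy $h(p)$ of the associated skew product. We call an invariant measure $\mu$ of this skew product a \emph{lift} of $p$ if it projects to the Bernoulli measure, and we write $h_\mu$ for its fiber entropy. The first step toward Theorem A holds in any dimension.

\begin{theob}
Let $p$ be symmetric, and let $\mu$ be an ergodic hyperbolic lift of $p$. Fix $k\ge1$ and $\lambda<h_\mu$. Let $g_1,\dots,g_k$ be independent random elements of length $n$. With probability tending to $1$ as $n\to\infty$, they freely generate a free group, and
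$$\htop(w(g_1,\dots,g_k))\ge\lambda n\|w\|\qquad\text{for all }w\in F_k.$$
\end{theob}

We allow $h_\mu=0$. We do not assume that $\mu$ comes from a stationary measure. This matters for Theorem A, since the measures given by the variational principle need not be of that kind. On surfaces, the lower bound has a matching upper bound.

\begin{theoc}
Let $p$ be a symmetric, finitely supported probability measure on the diffeomorphisms of a closed surface. Fix $k\geq1$ and $\eps>0$. Let $g_1,\dots,g_k$ be independent random elements of length $n$. With probability tending to $1$,
$$\bigl|\htop(w(g_1,\dots,g_k))-h(p)\,n\|w\|\bigr|\le\eps n\|w\|\qquad\text{for all }w\in F_k.$$
\end{theoc}

The same method gives two further results. The first needs no symmetry.

\begin{theod}
Let $p$ be a finitely supported probability measure on the diffeomorphisms of a closed surface, and let $g_n$ be a random element of length $n$. Then $\htop(g_n)/n$ converges to $h(p)$ in probability and in mean.
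\end{theod}

The second is a version for random words of the subexponential growth of derivatives obtained in \cite{hkr} for periodic groups.

\begin{theoe}
In the setting of Theorem D, suppose that the support of $p$ generates a group $G$ of area-preserving diffeomorphisms. Assume one of the following:
\begin{enumerate}
\item $p$ is symmetric and $G$ has no free subgroup;
\item the probability that $g_n$ has finite order does not tend to $0$.
\end{enumerate}
Then $\frac1n\log\max_x\|Dg_n(x)\|\to0$ along almost every trajectory of the random walk.
\end{theoe}

Let us mention the closest earlier results. Random subgroups were shown to be free by Aoun \cite{aoun} for linear groups that are not virtually solvable, and by Gilabert Vio \cite{gv} for proximal groups of circle diffeomorphisms. For nonelementary random walks on mapping class groups, the analog of Theorem D is due to Karlsson \cite{karlsson} and Dahmani and Horbez \cite{dh}, and random subgroups are purely pseudo-Anosov by Taylor and Tiozzo \cite{tt}. These results on mapping classes give no information for groups isotopic to the identity. Hurtado and Xue \cite{hx} proved a Tits alternative for certain groups containing an Anosov diffeomorphism of the torus.

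Our lower bound uses Katok's construction of orbits by shadowing \cite{katok}, and our upper bound rests on the theory of Yomdin \cite{yomdin} and Buzzi \cite{buzzi}. We take from \cite{hkr} the idea of embedding the skew product in a single diffeomorphism. Katok's construction produces orbits over words selected by the construction. The additional point here is that it can be carried out over \emph{every} reduced word in a few prescribed random letters.

\section{Preliminary results}

\subsection{The skew product}

Let $M$ be a closed manifold of positive dimension, and let $p$ be a probability measure with finite support $S$ on its diffeomorphisms. To a word $u=(s_0,\dots,s_{n-1})$ in $S$ we associate the map $f_u=s_{n-1}\circ\dots\circ s_0$. A \emph{random word} of length $n$ is one with law $p^{\otimes n}$. If $p$ is symmetric and $u$ is a random word, then so is $\bar u=(s_{n-1}^{-1},\dots,s_0^{-1})$, and $f_{\bar u}=f_u^{-1}$.

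Let $\Omega=S^{\Z}$, with the shift $\sigma$ and the measure $\PP=p^{\otimes\Z}$. The skew product is
$$F:\Omega\times M\to\Omega\times M,\qquad F(\omega,x)=(\sigma\omega,\omega_0(x)).$$
We write $F^i(\omega,x)=(\sigma^i\omega,f^i_\omega(x))$ for $i\in\Z$.

A \emph{lift} of $p$ is an $F$-invariant probability measure $\mu$ that projects to $\PP$. Its conditional measures $\mu_\omega$ on $M$ satisfy $(f^i_\omega)_*\mu_\omega=\mu_{\sigma^i\omega}$ almost surely. For $B\subset\Omega\times M$, we abbreviate $\mu_\omega(\{x:(\omega,x)\in B\})$ to $\mu_\omega(B)$. Since $\PP$ is ergodic, almost every ergodic component of a lift is a lift. An ergodic lift is \emph{hyperbolic} if the cocycle $Df^n_\omega(x)$ has no zero Lyapunov exponent. The exponents may all have the same sign.

\subsection{Entropy}

For a finite open cover $\mathcal V$ of $M$ and a word $u=(s_0,\dots,s_{n-1})$, let $N_{\mathcal V}(u)$ be the smallest cardinality of a subcover of
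$$\mathcal V\vee s_0^{-1}\mathcal V\vee\dots\vee(s_{n-2}\circ\dots\circ s_0)^{-1}\mathcal V.$$
For a concatenation of words we have
\begin{equation}\label{submult}
N_{\mathcal V}(uv)\le N_{\mathcal V}(u)N_{\mathcal V}(v).
\end{equation}
By the subadditive ergodic theorem, $\frac1n\log N_{\mathcal V}(\omega_0,\dots,\omega_{n-1})$ converges almost surely to a constant $h(p,\mathcal V)$. We set $h(p)=\sup_{\mathcal V}h(p,\mathcal V)$. This number is finite because the maps in $S$ are Lipschitz.

For a finite Borel partition $\mathcal P$ of $M$, put $\mathcal P^n_\omega=\bigvee_{0\le i<n}(f^i_\omega)^{-1}\mathcal P$. We use the following standard facts (see the survey \cite{kl}).

\begin{prop}\label{facts}
Let $\mu$ range over the ergodic lifts of $p$.
\begin{enumerate}
\item The sequence $-\frac1n\log\mu_\omega(\mathcal P^n_\omega(x))$ converges $\mu$-almost everywhere to a constant $h_\mu(\mathcal P)$ \cite{bog}. The fiber entropy is $h_\mu=\sup_{\mathcal P}h_\mu(\mathcal P)$.
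\item We have $h(p)=\sup_\mu h_\mu$ \cite{lw,bog}.
\item The fiber entropy is at most the sum of the positive exponents \cite{bb}. The same holds for $F^{-1}$. Hence, on a surface, $\mu$ is hyperbolic if $h_\mu>0$.
\end{enumerate}
\end{prop}

We say that a finite set $X\subset M$ is \emph{$(\omega,T,m,\delta)$-separated} if, for any distinct $x,x'\in X$, there is $i$ with $T\le i<m$ and $d(f^i_\omega x,f^i_\omega x')>\delta$. The next lemma is the fibered form of a counting argument from \cite{katok}.

\begin{lema}\label{separated}
Let $\mu$ be an ergodic lift and let $\lambda<h_\mu$. There is $\delta>0$ with the following property. For all $\gamma>0$ and $T\ge0$, and for $\omega$ in a set whose measure tends to $1$ as $m\to\infty$, every Borel set of $\mu_\omega$-measure at least $\gamma$ contains an $(\omega,T,m,3\delta)$-separated set with at least $e^{\lambda m}$ points.
\end{lema}

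\begin{proof}
Choose $\mathcal P=\{P_1,\dots,P_q\}$ and $\theta>0$ with $h_\mu(\mathcal P)>\lambda+3\theta$. Choose $\kappa>0$ so that, for large $m$, a Hamming ball of radius $5\kappa m$ in $\{1,\dots,q\}^m$ has at most $e^{\theta m}$ elements. Take compact sets $K_j\subset P_j$ whose union $K$ satisfies $\mu(\Omega\times K)>1-\kappa$, and let $3\delta$ be smaller than their mutual distances.

Given $\omega$ and $m$, call $x$ \emph{typical} if $\mu_\omega(\mathcal P^m_\omega(x))\le e^{-(\lambda+2\theta)m}$ and if $f^i_\omega x\notin K$ for at most $2\kappa m$ indices $0\le i<m$. By Proposition \ref{facts}(1), the ergodic theorem and Markov's inequality, the other points have $\mu_\omega$-measure at most $\gamma/2$ with probability tending to $1$.

For such an $\omega$, let $\mu_\omega(Y)\ge\gamma$, and let $X$ be a maximal $(\omega,T,m,3\delta)$-separated set of typical points of $Y$. Every typical point of $Y$ stays within $3\delta$ of some point of $X$ at the times $T\le i<m$. For large $m$, the $\mathcal P$-itineraries of these two points differ in at most $T+4\kappa m\le5\kappa m$ places. Therefore
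$$\gamma/2\le|X|\,e^{\theta m}e^{-(\lambda+2\theta)m},$$
which gives $|X|\ge e^{\lambda m}$ for large $m$.
\end{proof}

\subsection{A smooth model for the skew product}

The following construction appears in \cite{hkr} for maps isotopic to the identity. Passing to a larger sphere removes that assumption.

\begin{lema}\label{model}
The map $F$ is conjugate to the restriction of a $C^\infty$ diffeomorphism $\Phi$ of a closed manifold to a compact, locally maximal invariant set. Under this conjugacy, hyperbolic lifts become hyperbolic measures of $\Phi$.
\end{lema}

\begin{proof}
Embed $M$ in $\s^D$ with $D\ge2\dim M+2$. In this dimension any two embeddings of $M$ are isotopic. By isotopy extension, each $s\in S$ extends to a diffeomorphism $\hat s$ of $\s^D$ isotopic to the identity. Consider a flow that fixes $M$ pointwise and is given by $v\mapsto e^{-t}v$ in a tubular neighborhood. After composing $\hat s$ with a large time map of this flow, we have $d(\hat s x,M)\le\frac12d(x,M)$ near $M$.

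Identify $(\Omega,\sigma)$ with a locally maximal hyperbolic horseshoe of a diffeomorphism $\psi$ of $\s^2$. The cylinders $\{\omega_0=s\}$ are disjoint compact sets. Using the isotopies and cutoff functions, choose a smooth family $(\phi_z)_{z\in\s^2}$ of diffeomorphisms of $\s^D$ with $\phi_z=\hat s$ near $\{\omega_0=s\}$. Set
$$\Phi(z,x)=(\psi(z),\phi_z(x)).$$
Its restriction to $\Omega\times M$ is $F$.

If a full orbit stays near $\Omega\times M$, then its first coordinate lies in $\Omega$. The distance from its second coordinate to $M$ at least doubles at each backward step, so it is zero. This proves local maximality. Finally, the exponents of a lift for $\Phi$ are its exponents along $M$, those of the horseshoe, and normal exponents that are at most $-\log2$.
\end{proof}

From now on, $d$ denotes both the product distance on $\s^2\times\s^D$ and the distance that $M$ inherits from $\s^D$.

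\subsection{Consequences of the smooth model}

We first obtain an upper bound valid for every word.

\begin{lema}\label{upper}
For every $\eps>0$, there is a finite open cover $\mathcal V$ of $M$ such that every word $v$ of length $L\geq1$ satisfies
$$\htop(f_v)\le\eps L+\log N_{\mathcal V}(v).$$
\end{lema}

\begin{proof}
By \cite{buzzi}, a $C^\infty$ map of a closed manifold is asymptotically entropy expansive. Together with Bowen's inequality \cite[Theorem 2.4]{bowen}, this gives $\delta>0$ such that every compact $\Phi$-invariant set $Y$ satisfies
$$\htop(\Phi|_Y)\le\eps+\limsup_{t\to\infty}\frac1t\log r_Y(t,\delta).$$
Here $r_Y(t,\delta)$ is the smallest cardinality of a $(t,\delta)$-spanning subset of $Y$.

Let $\mathcal V$ have mesh smaller than $\delta$. Let $\omega$ be the periodic sequence obtained by repeating $v$, and let $Y$ be the product of its orbit with $M$. On each fiber, $\Phi^L$ is conjugate to $f_v$, so $\htop(\Phi|_Y)=\htop(f_v)/L$. By \eqref{submult},
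$$r_Y(t,\delta)\le\sum_{i=0}^{L-1}N_{\mathcal V}(\omega_i,\dots,\omega_{i+t-1})\le L\,|\mathcal V|^{2L}N_{\mathcal V}(v)^{t/L}.$$
The lemma follows.
\end{proof}

Next we recall Katok's shadowing lemma, in the form of \cite[Theorem 5.1]{pollicott}. Let $\mu$ be an ergodic hyperbolic measure of $\Phi$. There are compact sets $\Lambda_1\subset\Lambda_2\subset\cdots$, whose union has full measure and which satisfy $\Phi^{\pm1}(\Lambda_l)\subset\Lambda_{l+1}$, and there are numbers $\eps_l\in(0,1]$, with the following property. For every small $\eta>0$ there are numbers $\beta_l>0$ such that, whenever
$$\xi_i\in\Lambda_{l_i},\qquad|l_i-l_{i-1}|\le1,\qquad d(\Phi\xi_{i-1},\xi_i)\le\beta_{l_i}\qquad(i\in\Z),$$
there is a unique point $\xi$ with $d(\Phi^i\xi,\xi_i)\le\eta\eps_{l_i}$ for all $i$.

\begin{lema}\label{shadow}
Let $\mu$ be an ergodic hyperbolic lift and let $\delta>0$. There is a Borel set $Q\subset\Omega\times M$ with $\mu(Q)>0$ and with the following property. Let $\omega^*\in\Omega$, and let $(q_j)_{j\in\Z}$ be a strictly increasing sequence of integers with bounded gaps $n_j=q_{j+1}-q_j$. Let $z_j=(\alpha^j,x_j)$ satisfy
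$$z_j\in Q,\qquad F^{n_j}(z_j)\in Q,\qquad \alpha^j_i=\omega^*_{q_j+i}\quad(0\le i<n_j).$$
Then there are $y\in M$ and $\rho>0$ such that:
\begin{enumerate}
\item $d(f^{q_j+i}_{\omega^*}y,\,f^i_{\alpha^j}x_j)\le\delta$ for all $j$ and all $0\le i<n_j$;
\item if $d(f^i_{\omega^*}y',f^i_{\omega^*}y)\le\rho$ for all $i\in\Z$, then $y'=y$.
\end{enumerate}
\end{lema}

\begin{proof}
Take $\eta<\delta$ smaller than the distances between the cylinders $\{\omega_0=s\}$, and so small that every full orbit staying within $\eta$ of $\Omega\times M$ lies in this set. Choose numbers $\beta_l$ that work for both $\eta$ and $\eta/2$. Fix $l$ with $\mu(\Lambda_l)>0$. Let $Q$ be a subset of $\Lambda_l\cap(\Omega\times M)$ with positive measure and diameter at most $\beta_l$.

For $0\le i<n_j$, put $\xi_{q_j+i}=F^i(z_j)$ and $l_{q_j+i}=l+\min(i,n_j-i)$. The shadowing lemma applies. Let $\xi$ be the point it gives for $\eta/2$. By the choice of $\eta$, this point lies in $\Omega\times M$, and $\Phi^i\xi$ lies over the same cylinder as $\xi_i$. Thus $\xi=(\omega^*,y)$ for some $y$, and (1) holds.

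The indices $l_i$ are bounded, so $\rho=\frac\eta2\min_i\eps_{l_i}$ is positive. Uniqueness for the constant $\eta$ gives (2).
\end{proof}

\section{Free subgroups from hyperbolic measures}

In this section we prove Theorem B. Fix an ergodic hyperbolic lift $\mu$ and a number $\lambda<h_\mu$. Let $\delta$ be given by Lemma \ref{separated}, and let $Q$ be given by Lemma \ref{shadow}.

The difficulty is that a long reduced word in a few random letters is not a typical sequence. Only its short windows are typical, so we must pass from each window to the next without accumulating any loss of measure. We do this by changing orbits only at times when $Q$ has fiber measure at least a fixed constant. We first treat a single window, and then a reduced word.

\subsection{The case of a single window}

Choose $c\in(0,1)$ such that
$$E_0=\{\omega:\mu_\omega(Q)\ge c\}$$
has positive measure. Then $E=Q\cap(E_0\times M)$ has positive $\mu$-measure.

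\begin{prop}\label{window}
Let $\eta>0$. There are integers $r\ge T\ge1$ and a map $\Gamma$ from $\Omega$ to the subsets of $\{0,\dots,T-1\}$, depending only on the coordinates $\omega_{-r},\dots,\omega_{r-1}$, with the following property. For every large $m$, with probability at least $1-5\eta$:
\begin{enumerate}
\item $\Gamma(\omega)$ is nonempty;
\item for every $t\in\Gamma(\omega)$, there are $t'\in\Gamma(\sigma^m\omega)$ and an $(\omega,T,m,3\delta)$-separated set $X$ with $|X|\ge e^{\lambda m}$, such that
$$F^t(\omega,x)\in Q\quad\text{and}\quad F^{m+t'}(\omega,x)\in Q\qquad\text{for all }x\in X.$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $B_T$ be the set of points $z$ such that $F^t(z)\notin E$ for all $0\le t<T$. By ergodicity, $\mu(B_T)\to0$. Fix $T$ so large that
$$W=\{\omega:\mu_\omega(B_T)\le c/2\}$$
has measure at least $1-\eta$. Put
$$\Gamma'(\omega)=\{0\le t<T:\sigma^t\omega\in E_0\}.$$
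If $\omega\in W$, some point over $\omega$ visits $E$ before time $T$, so $\Gamma'(\omega)$ is nonempty.

Suppose that $\sigma^m\omega\in W$, and let $t\in\Gamma'(\omega)$. Outside a null set of sequences, we have
$$\mu_\omega(F^{-t}Q)\ge c\qquad\text{and}\qquad\mu_\omega(F^{-m}B_T)\le c/2.$$
Each point of $F^{-t}Q\setminus F^{-m}B_T$ visits $E$ at some time $m+t'$ with $0\le t'<T$. Hence there is one such $t'$ with
$$\mu_\omega\bigl(F^{-t}Q\cap F^{-(m+t')}E\bigr)\ge\frac{c}{2T}.$$
By the definition of $E$, we have $t'\in\Gamma'(\sigma^m\omega)$. For large $m$, and outside a further set of measure $\eta$, Lemma \ref{separated} with $\gamma=c/(2T)$ provides the set $X$. Thus (1) and (2) hold for $\Gamma'$ with probability at least $1-3\eta$.

The map $\Gamma'$ is measurable and takes finitely many values. It therefore agrees, outside a set of measure $\eta$, with a map $\Gamma$ depending only on the coordinates in $[-r,r)$, for some $r\ge T$. Discarding the sequences for which the two maps differ at $\omega$ or at $\sigma^m\omega$ costs at most $2\eta$.
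\end{proof}

We call a word $(v_{-r},\dots,v_{m+r-1})$ a \emph{good window} if it extends to a sequence $\omega$ satisfying (1) and (2). We call such an $\omega$ a \emph{witness}. For large $m$, a random word of length $m+2r$ is a good window with probability at least $1-5\eta$.

\subsection{The case of a reduced word}

Let $u_1,\dots,u_k$ be independent random words of length $n$. If $p$ is symmetric, our \emph{letters} are the $2k$ symbols $u_i,\bar u_i$. Otherwise, they are the $k$ symbols $u_i$. A nonempty sequence of letters is \emph{cyclically reduced} if $u_i$ and $\bar u_i$ are never adjacent in the cyclic order.

\begin{prop}\label{reduced}
With probability tending to $1$ as $n\to\infty$, the following holds. For every cyclically reduced sequence of $\ell$ letters, with concatenation $v$, the map $f_v$ has infinite order and satisfies $\htop(f_v)\ge\lambda n\ell$.
\end{prop}

\begin{proof}
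Fix $\eta>0$, and take $T$, $r$ and $\Gamma$ from Proposition \ref{window}. Cut each letter into two blocks, of lengths $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. In a reduced concatenation, the \emph{window} of a block consists of the block together with $r$ entries on each side.

\emph{All windows are good.} The window of the first block of a letter $U$ consists of the last $r$ entries of the preceding letter $U'$, followed by the first $\lfloor n/2\rfloor+r$ entries of $U$. The case $U'=\bar U$ is excluded. If $U'=U$, these two sets of entries are disjoint for large $n$. In every other case, $U'$ and $U$ are independent. So this window is a random word. The same reasoning applies to second blocks.

There are at most $8k^2$ possible windows. For large $n$, they are therefore all good with probability at least $1-40k^2\eta$. Since $\eta$ is arbitrary, it suffices to prove the conclusion when all windows are good.

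\emph{Construction of orbits.} Let $\omega^*$ be the periodic sequence obtained by repeating $v$, and put $g=f_v$. Let $\tau_j$, for $j\in\Z$, be the starting positions of its blocks, with $\tau_0=0$. Put
$$m_j=\tau_{j+1}-\tau_j,\qquad\Gamma_j=\Gamma(\sigma^{\tau_j}\omega^*).$$
Choose a witness $\omega^j$ for the window of the $j$th block. It agrees with $\sigma^{\tau_j}\omega^*$ on $[-r,m_j+r)$, so
$$\Gamma(\omega^j)=\Gamma_j,\qquad\Gamma(\sigma^{m_j}\omega^j)=\Gamma_{j+1}.$$
In particular, each $\Gamma_j$ is nonempty. Property (2) of Proposition \ref{window} gives a map $\pi_j:\Gamma_j\to\Gamma_{j+1}$, namely $t\mapsto t'$, and a set $X_j(t)$ for each $t\in\Gamma_j$.

We make all these choices $2\ell$-periodic in $j$. The self-map $\pi_{2\ell-1}\circ\dots\circ\pi_0$ of the finite set $\Gamma_0$ has a periodic point. Hence there is a sequence $(t_j)_{j\in\Z}$ with $t_j\in\Gamma_j$ and $t_{j+1}=\pi_j(t_j)$.

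Choose any points $x_j\in X_j(t_j)$, and set
$$q_j=\tau_j+t_j,\qquad z_j=F^{t_j}(\omega^j,x_j).$$
The gaps $n_j=m_j+t_{j+1}-t_j$ are bounded and, for large $n$, positive. Both $z_j$ and $F^{n_j}(z_j)$ lie in $Q$. Since $t_{j+1}<T\le r$, the entries of $\omega^j$ on $[t_j,m_j+t_{j+1})$ are those of $\omega^*$ on $[q_j,q_{j+1})$. Lemma \ref{shadow} now gives a point $y\in M$. In particular,
\begin{equation}\label{follow}
d(f^{\tau_j+i}_{\omega^*}y,\,f^i_{\omega^j}x_j)\le\delta\qquad(j\in\Z,\ T\le i<m_j).
\end{equation}

\emph{The order of $g$.} If $g$ had finite order, there would be only finitely many distinct maps $f^i_{\omega^*}$. Every point sufficiently close to $y$ would then stay within $\rho$ of the orbit of $y$, contrary to Lemma \ref{shadow}(2).

\emph{The entropy of $g$.} Let $R\ge1$. Vary $x_j$ for $0\le j<2\ell R$, keeping the other points fixed. The number of choices is at least
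$$\prod_{j=0}^{2\ell R-1}e^{\lambda m_j}=e^{\lambda n\ell R}.$$
By \eqref{follow} and the separation of the sets $X_j(t_j)$, two different choices give orbits that are more than $\delta$ apart at some time in $[0,n\ell R)$.

We have $f^{n\ell q+i}_{\omega^*}=f^i_{\omega^*}\circ g^q$, and the maps $f^i_{\omega^*}$ with $0\le i<n\ell$ are uniformly continuous. So the resulting points form an $(R,\delta')$-separated set for $g$, with $\delta'>0$ independent of $R$. Letting $R\to\infty$ gives $\htop(g)\ge\lambda n\ell$.
\end{proof}

\begin{proof}[\textbf{End of the proof of Theorem B}]
Write $g_i=f_{u_i}$. If $w\in F_k$ is nontrivial, then $w(g_1,\dots,g_k)$ is conjugate to $f_v$, where $v$ is a cyclically reduced concatenation of $\|w\|$ letters. Order and entropy are invariant under conjugacy. Proposition \ref{reduced} therefore gives both assertions, simultaneously for all $w$.
\end{proof}

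\section{The entropy alternative on surfaces}

In this section $M$ is a surface. We prove Theorems C and D together, and then deduce Theorem A. We keep the letters of the previous section.

\begin{prop}\label{twosided}
Let $\eps>0$. With probability tending to $1$, every cyclically reduced concatenation $v$ of $\ell$ letters satisfies
$$|\htop(f_v)-h(p)\,n\ell|\le\eps n\ell.$$
\end{prop}

\begin{proof}
Let $\mathcal V$ be given by Lemma \ref{upper} for $\eps/2$. Each letter $U$ is a random word. So, with probability tending to $1$, all letters satisfy
$$\log N_{\mathcal V}(U)\le(h(p)+\eps/2)n.$$
The upper bound follows from \eqref{submult} and Lemma \ref{upper}.

The lower bound is trivial if $h(p)=0$. Otherwise, Proposition \ref{facts} gives an ergodic lift $\mu$ with $h_\mu>\max(h(p)-\eps,0)$, and this lift is hyperbolic. Apply Proposition \ref{reduced} with $\lambda=h(p)-\eps$.
\end{proof}

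\begin{proof}[\textbf{Proof of Theorems C and D}]
Theorem C follows from Proposition \ref{twosided} by conjugating each $w$ to its cyclic reduction. The case $k=\ell=1$, which needs no symmetry, gives the convergence in probability in Theorem D. By Lemma \ref{upper} and \eqref{submult}, the variables $\htop(g_n)/n$ are uniformly bounded, so they also converge in mean.
\end{proof}

\begin{proof}[\textbf{End of the proof of Theorem A}]
Let $p$ be the uniform measure on $S$. By Theorem D, the limit exists and equals $h(p)$. Suppose that it is positive. Apply Theorem C with $k=2$ and with $\eps h$ in place of $\eps$. For large $n$, we obtain elements $a,b\in G$ satisfying the required inequalities with $H=nh$. Every nontrivial reduced word in $a$ and $b$ has positive entropy, so these elements generate a free group of rank $2$.
\end{proof}

\section{Area-preserving diffeomorphisms of surfaces}

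In this section we prove Theorem E. In the area-preserving case, exponential growth of derivatives is enough to produce a hyperbolic lift.

\subsection{Growth of derivatives}

By the subadditive ergodic theorem, $\frac1n\log\max_x\|Df^n_\omega(x)\|$ converges almost surely and in mean to a constant $\chi(p)\ge0$.

\begin{lema}\label{growth}
Suppose that $M$ is a surface and that the maps in $S$ preserve area. If $\chi(p)>0$, then $p$ has an ergodic hyperbolic lift.
\end{lema}

\begin{proof}
Let $\hat F$ be the map induced by $F$ on $\Omega\times T^1M$, and let $\varphi(\omega,v)=\log\|D\omega_0(v)\|$. For each word $u$, choose a unit vector $v_u$ that is maximally expanded by $Df_u$. Let $\nu_n$ be the image of $\PP$ under $\omega\mapsto(\omega,v_{(\omega_0,\dots,\omega_{n-1})})$, and put
$$\hat\mu_n=\frac1n\sum_{i=0}^{n-1}\hat F^i_*\nu_n.$$
These measures project to $\PP$, and the chain rule gives
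$$\int\varphi\,d\hat\mu_n=\frac1n\,\EE\log\max_x\|Df^n_\omega(x)\|.$$
Any weak limit is $\hat F$-invariant, projects to $\PP$, and gives $\varphi$ the integral $\chi(p)$.

Since $\PP$ is ergodic, some ergodic component of this limit projects to $\PP$ and gives $\varphi$ a positive integral. Its projection to $\Omega\times M$ is an ergodic lift with a positive exponent. Preservation of area forces the other exponent to be negative.
\end{proof}

\subsection{Proof of Theorem E}

\begin{proof}[\textbf{Proof of Theorem E}]
Suppose that $\chi(p)>0$. By Lemma \ref{growth}, there is an ergodic hyperbolic lift. If $p$ is symmetric, Theorem B gives a free subgroup, contrary to (1). For any $p$, Proposition \ref{reduced} with $k=\ell=1$ shows that $g_n$ has infinite order with probability tending to $1$, contrary to (2). Hence $\chi(p)=0$.
\end{proof}

\end{document}
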